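\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

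\title{Family Floer Mirrors of Positive Log Calabi--Yau Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the family Floer mirror of every Lagrangian torus fibration over the plane whose singular fibres are focus-focus or elliptic and whose base is a positive cone near infinity. The mirror is an open subset of the analytified minimal resolution of a fibre of the Gross--Hacking--Keel family, and the periods of that fibre are the exponentiated symplectic areas. This covers all positive Looijenga pairs, and the hyperK\"ahler rotations of all rational elliptic surfaces with an additive fibre removed. For the seven isotrivial types with one remaining singular fibre we identify the open subset exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

The Strominger--Yau--Zaslow picture describes a mirror as the dual of a Lagrangian torus fibration, corrected by holomorphic discs. For surfaces it has two precise forms. On the symplectic side, family Floer theory \cite{Fu,Tu,Yuan} glues the Maurer--Cartan spaces of the smooth fibres into an analytic space $\check X$ over the Novikov field $\Lambda$. On the algebraic side, Gross, Hacking and Keel \cite{GHK} attach to a Looijenga pair $(Y,D)$ a family of affine surfaces, which is algebraic over the whole complexified K\"ahler torus when the pair is positive. One expects $\check X$ to lie in the member of this family selected by the symplectic class.

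Cheung and Lin \cite{CL} proved this for three surfaces $X_{II}$, $X_{III}$, $X_{IV}$. Each is a hyperK\"ahler rotation of an elliptic surface with one singular fibre of the indicated type. Their argument lists all the walls, which are finite in number and carry polynomial functions. They raised the same question for the types $I_0^*$, $IV^*$, $III^*$, $II^*$, where the walls are dense, and for deformations with several singular fibres.

Several related results are known. Bardwell-Evans, Cheung, Hong and Lin \cite{BCHL} recover the canonical scattering diagram of a Looijenga pair from discs on a part of a Lagrangian fibration. Yuan identifies the family Floer mirror in examples with a circle symmetry, such as the $A_n$ smoothings \cite{YuanAn}. Groman and Varolgunes \cite{GV} and Groman \cite{Gr2} construct and study a closed string mirror, defined by relative symplectic cohomology instead of discs. To our knowledge, the family Floer mirror itself has not been identified in any example with dense walls.

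We prove the comparison in the whole positive range. Write $B_0$ for the set of regular values of the fibration and $F$ for the class of a fibre.

\begin{thm}\label{main}
Let $\pi:(X,\omega)\to B$ be a Lagrangian torus fibration over a plane, with focus-focus or elliptic singular fibres and a positive end (Definition \ref{setting}). There are a positive Looijenga pair $(Y,D)$, whose affine manifold agrees with $B$ near infinity, and an isometry $\iota:D^\perp\to H_2(X,\Z)/\Z F$ with the following property.

Let $U_\omega$ be a fibre over $\Lambda$ of the Gross--Hacking--Keel family of $(Y,D)$ with period point
\[
\alpha\longmapsto T^{\omega(\iota\alpha)},
\]
and let $\widetilde U_\omega$ be its minimal resolution. Then there is a proper continuous surjection $\rho:\widetilde U_\omega^{\an}\to B$ such that the family Floer mirror $\check X\to B_0$ is isomorphic to $\rho^{-1}(B_0)\to B_0$. If $\omega$ vanishes on no class of square $-2$, then $\widetilde U_\omega=U_\omega$.
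\end{thm}

The fibres need not be special Lagrangian, and nothing is assumed about the walls.

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $Y'$ be any rational elliptic surface and $D'$ a fibre of additive type. Theorem \ref{main} applies to every hyperK\"ahler rotation of $Y'\setminus D'$ in which the elliptic fibres are Lagrangian.
\item Up to toric blow-ups, every deformation class of positive Looijenga pairs occurs in Theorem \ref{main}, with every period point $\alpha\mapsto T^{\lambda(\alpha)}$, $\lambda\in\Hom(D^\perp,\R)$.
\end{enumerate}
\end{cor}

Suppose that $Y'\setminus D'$ has a single singular fibre, of type $*\in\{II,III,IV,I_0^*,IV^*,III^*,II^*\}$, and denote the rotation by $X_*$. In these cases the open subset can be written down.

\begin{thm}\label{seven}
Let $U_*$ be the complex affine surface with trivial period point in the mirror family attached to $X_*$. Then
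\[
\check X_*\cong\{q\in (U_*\otimes\Lambda)^{\an}:\ |f(q)|>1\text{ for some }f\in\C[U_*]\}.
\]
For the four starred types, $\check X_*$ is the locus $\max_i|x_i|>1$ in the following surface:
\begin{align*}
I_0^*&:\quad x_1x_2x_3=(x_1+x_2+x_3)^2, &
IV^*&:\quad x_3^2+x_1x_2x_3=x_2^3+x_1^2x_3,\\
III^*&:\quad x_3^2+x_1x_2x_3=x_2^3+x_1^3x_2, &
II^*&:\quad x_3^2+x_1x_2x_3=x_2^3+x_1^5 .
\end{align*}
\end{thm}

The first three types recover the comparison of \cite{CL} with the Gross--Hacking--Keel mirror. The other four answer the question raised there.

Here is the idea of the proof. We do not compute the walls. We first deform the fibration, keeping $\omega$ fixed, until all its singular fibres are nodal. A linear elliptic equation on $B$ then yields a closed form $\eta$ that plays the role of the imaginary part of a holomorphic volume form. For an almost complex structure adapted to a generic $\eta$, following walls backwards shows two things: all gluing maps are Hamiltonian, and near a node they are standard to any given order. A cohomological argument then fills in the nodes and adds a cycle of rational curves at infinity. The result is a proper analytic surface with a divisor of positive self-intersection, so it is a Looijenga pair. We compute its lattice and its periods from the fibration, and a theorem of Lai and Zhou \cite{LZ} locates it in the mirror family.

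The nodal model, the group of Hamiltonian gluings and the sheaf of monomials are due to Kontsevich and Soibelman \cite{KS1}. They also proposed proving algebraicity by compactifying a wall-crossing structure \cite{KS2}. Following walls backwards is the attractor flow argument of \cite{KS2,Lin2}. Our period formula is an analogue of those in \cite{RS,KL}. From Floer theory we use three known facts, stated as (F1)--(F3) in Section \ref{floer}. Facts of the same kind underlie \cite{CL}, and we quote them without proof.

\subsection{Structure}
Section \ref{ghk} recalls what we need about the algebraic mirror. Section \ref{setup} describes the fibrations and constructs $\eta$. Section \ref{ff} recalls the family Floer mirror and studies its walls. In Section \ref{compact} we compactify the mirror, and in Section \ref{comparison} we prove Theorem \ref{main}. Corollary \ref{cor} and Theorem \ref{seven} are proved in Section \ref{examples}. The deformation of the singular fibres is carried out in the appendix.

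\section{Looijenga Pairs and GHK Mirrors}\label{ghk}

\subsection{Positive Cones}\label{cones}
An \emph{integral linear cone} $B_\infty$ is a plane glued from unimodular cones $\sigma_{i,i+1}=\langle v_i,v_{i+1}\rangle$, $i\in\Z/n$. Its affine structure away from the origin is given by relations
\[
v_{i-1}+D_i^2\,v_i+v_{i+1}=0
\]
with integers $D_i^2$. Subdividing a cone changes these integers in the same way as blowing up a node of a cycle of curves. We subdivide freely and always take $n$ large.

Let $A$ be the intersection matrix of a cycle with self-intersections $D_i^2$. The cone is \emph{positive} if $A$ is not negative semi-definite. If $M$ is the monodromy of $B_\infty$, then $\det(-A)=\tr M-2$. Hence $\tr M<2$ implies positivity.

For a positive cone, the Perron--Frobenius theorem gives integers $a_i>0$ such that
\begin{equation}\label{H}
H=\sum a_iD_i\quad\text{satisfies}\quad H\cdot D_i>0\ \text{ for all }i.
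\end{equation}
The piecewise linear function with values $a_i$ at $v_i$ is then strictly convex across each ray. Rounding its unit polygon gives a smooth function $h>0$ on $B_\infty\setminus0$, homogeneous of degree one, such that the Hessian of $h^2$ is positive definite.

A Looijenga pair $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle $D=\sum D_i$. It determines a cone $B_{\mathrm{GHK}}$ as above, and it is called positive if this cone is. After toric blow-ups, $Y$ is the blow-up of a toric surface at $e(Y\setminus D)$ smooth points of the boundary \cite[Proposition 1.3]{GHK}. Placing one focus-focus singularity on the corresponding ray of the fan for each such point gives an affine plane with the same end as $B_{\mathrm{GHK}}$. It is the base of an almost toric fibration on $Y\setminus D$ with exact symplectic form \cite{Sy,Ev}. We call this the \emph{standard fibration}.

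\subsection{The Mirror Family}
Let $D^\perp\subset\Pic Y$ be the lattice orthogonal to all the $D_i$. The \emph{period point} of $(Y,D)$ is the restriction map $D^\perp\to\Pic^0(D)=\Gm$. A pair is \emph{generic} if it has no $(-2)$-curve disjoint from $D$.

\begin{thm}[Lai--Zhou {\cite[Theorem 1.8]{LZ}}]\label{LZ}
Let $(Y,D)$ be generic and positive. Over the torus $\Pic Y\otimes\Gm$, the Gross--Hacking--Keel family consists of affine surfaces with du Val singularities, and it compactifies to the universal family of marked pairs.
\end{thm}

We use the following consequence. Let $(\check Y,\check D)$ be a Looijenga pair and $\mu:\Pic\check Y\to\Pic Y$ an isometry with $\mu(\check D_i)=D_i$. Then $\check Y\setminus\check D$ is the minimal resolution of every fibre of the mirror family that has the same period point under $\mu$.

A marking in \cite{GHK2,LZ} must also preserve the effective classes $E$ with $E^2=K\cdot E=-1$. This is automatic here, since by Riemann--Roch such a class is effective exactly when $E\cdot H>0$. The marked period map of the family is an isomorphism of tori. Lai and Zhou show that it is the identity apart from one special case, so outside that case $U_\omega$ is the fibre $z^\beta=T^{\omega(\beta)}$, for any extension of $\omega\circ\iota$ to $H_2(Y)$. All of this applies over the algebraically closed field $\Lambda$.

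\section{The Geometric Set-Up}\label{setup}

\subsection{The Fibrations}
\begin{definition}\label{setting}
Let $(X,\omega)$ be a symplectic four-manifold and $\pi:X\to B\cong\R^2$ a proper map. We assume that $\pi$ is a fibration by Lagrangian tori $L_u$ over the complement $B_0$ of a finite set, and that each singular fibre is of one of two kinds.
\begin{itemize}
\item \emph{Focus-focus}: it is a pinched torus, as in an almost toric fibration.
\item \emph{Elliptic}: near it, $\pi$ is a holomorphic elliptic fibration with a section, and $\omega$ is the real part of a holomorphic symplectic form.
\end{itemize}
We say that $\pi$ has a \emph{positive end} if, outside compact sets, the symplectic affine structure of $B$ is isomorphic to that of a positive cone $B_\infty$.
\end{definition}

Let $\Gamma$ be the local system $H_2(X,L_u;\Z)$ on $B_0$, and put $\ell_\gamma(u)=\int_\gamma\omega$. This is an integral affine function. Its differential depends only on $m=\partial\gamma$, and we write it as $d\ell_m$ for any $m\in H_1(L_u;\R)$.

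The \emph{Ooguri--Vafa model} is the elliptic fibration over a small disc $\{|w|<r\}$ with one $I_1$ fibre, whose holomorphic symplectic form $\Omega'$ has periods $dw$ and $\frac1{2\pi i}\log w\,dw$. It carries a hyperK\"ahler metric \cite[Section 3]{GW}, and hence a complex structure with K\"ahler form $\omega=\re\Omega'$. Its thimble $\delta$ has $\int_\delta\Omega'=w$. We call $\pi$ \emph{nodal} if every singular fibre has a neighbourhood isomorphic to this model. Conjugating if necessary, we take each $w$ to be an oriented coordinate on $B$.

\begin{lem}\label{nodal}
Let $N$ be a neighbourhood of the singular values. There is a nodal fibration on $(X,\omega)$ that agrees with $\pi$ over $B\setminus N$.
\end{lem}

The proof is in Appendix \ref{app}. For a nodal fibration, $X$ is obtained from $T^2\times D^2$ by attaching one $2$-handle for each node. So $\Gamma$ is freely generated by the thimbles along any star of disjoint arcs to the nodes. In particular the Maslov index vanishes on $\Gamma$.

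\subsection{A Complex Affine Structure}
In the special Lagrangian case, the walls are located by the complex affine structure. We now construct a substitute in general. Cover the end of $B$ by finitely many sectors with linear coordinates. On the end, norms refer to these coordinates, and \emph{bounded} means bounded together with all derivatives.

\begin{prop}\label{eta}
Let $\pi$ be nodal with a positive end. There are a closed $2$-form $\eta$ vanishing on the fibres and a geometrically bounded $\omega$-tame almost complex structure $J$ with the following properties. Write $y_\gamma=\int_\gamma\eta$ and $dy_{\partial\gamma}=dy_\gamma$.
\begin{enumerate}
\item The form $\eta$ vanishes on $J$-complex lines, and $d\ell_m\wedge dy_m>0$ for all $m\ne0$.
\item Near each nodal fibre, $\eta=\im\Omega'$ and $J$ is the Ooguri--Vafa complex structure.
\item There is $c>0$ such that, on the end, $|d\ell_m(v)|\geq c|v|$ whenever $m\neq0$ is integral and $dy_m(v)=0$.
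\item If $p$ is a node with thimble $\delta$ and $\gamma\notin\Z\delta$, then $\lim_{u\to p}y_\gamma(u)\ne0$.
\item For each $E$, the $J$-holomorphic curves of area at most $E$ with boundary on a fibre near $p$ represent only finitely many elements of $\Gamma/\Z\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose we have closed $1$-forms $dy_m$ on $B_0$, depending linearly on $m$. In action-angle coordinates, $\omega=\sum d\ell_i\wedge d\theta_i$, and we put $\eta=\sum dy_i\wedge d\theta_i$. Another choice of angle coordinates changes this by a $2$-form pulled back from $B$. So a partition of unity gives a global closed form $\eta$ vanishing on the fibres. We measure angles from the holomorphic section near each node, and from one Lagrangian section on the end. Call $dy$ \emph{positive} if $d\ell_m\wedge dy_m>0$ for all $m\neq0$. This is a convex condition.

\emph{Step 1: a positive $dy$ over a large disc.} Choose a conformal structure on $B$ that is given by $w$ near each node, and let $*$ be its Hodge star. There is a unique $1$-form $\kappa$ with $d{*}d\ell_m=-\kappa\wedge d\ell_m$ for all $m$. It vanishes near the nodes, where the $\ell_m$ are harmonic. The forms
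\[
dy_m=f_1\,{*}d\ell_m+f_2\,d\ell_m
\]
are positive exactly when $f_1>0$. They are closed exactly when
\begin{equation}\label{gaud}
df_2={*}df_1+f_1\kappa .
\end{equation}
Embed the disc in $S^2$ and extend $*$ and $\kappa$. The elliptic operator $f\mapsto d({*}df+f\kappa)$ has an adjoint with no term of order zero. As in Gauduchon's theorem \cite{Ga}, the maximum principle shows that its kernel is spanned by a positive function $f_1$. Since $H^1(S^2,\R)=0$, equation \eqref{gaud} then has a solution $f_2$.

\emph{Step 2: the nodes.} Near a node, $f=f_1+if_2$ is holomorphic and $dy_m=\im(fP_m\,dw)$, where $P_m=m_1+\frac{m_2}{2\pi i}\log w$. The model forms are $dy^0_m=\im(P_m\,dw)$. Take the primitives that vanish at $w=0$. Since $|m_2|\le C|P_m|$, radial integration gives
\[
|y_m|+|y^0_m|\le C|w||P_m|.
\]
Replace $y_m$ by $\chi y^0_m+(1-\chi)y_m$, where $\chi$ is a radial cut-off function equal to $1$ near the node. The density of $d\ell_m\wedge dy_m$ becomes
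\[
\bigl(\chi+(1-\chi)f_1+O(|w||d\chi|)\bigr)|P_m|^2 .
\]
This is positive if $\chi$ varies slowly enough in $\log|w|$.

\emph{Step 3: the end.} Choose $C_0$ so that $\{h\ge C_0\}$ lies in the end. Let $\phi$ be a convex function of $h$ that is zero for $h\le C_0$, strictly convex for $h>C_0$, and equal to $h^2$ plus a constant for large $h$. Extend it by zero to $B$, and put
\[
y^\infty_m=\frac{d\ell_m\wedge d\phi}{d\ell_1\wedge d\ell_2}.
\]
The density of $d\ell_m\wedge dy^\infty_m$ is the Hessian of $\phi$ evaluated on $(-m_2,m_1)$. So $dy^\infty$ is semi-positive everywhere and uniformly positive on $\{h\geq C_0+1\}$.

Apply Steps 1 and 2 to the disc bounded by $\{h=C_0+2\}$. On the annulus $\{C_0+1\le h\le C_0+2\}$, the form $dy$ is cohomologous to one supported in a strip around a ray. Cut off the exact difference and continue the strip to infinity. This extends $dy$ to a closed form that is bounded on the end. After adding a large multiple of $dy^\infty$, it is positive on $B_0$, and bounded and uniformly positive on the end. This gives (3).

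\emph{Step 4: genericity.} Fix a node $p$ and join it to the other nodes $p_j$ by disjoint arcs. The thimbles $\delta_j$ along these arcs form a basis of $\Gamma/\Z\delta$. Take a small loop around $p_j$, with a tail that runs to infinity, avoids the arcs, and ends as a ray. Label the loop by a class in $H^1(L;\R)$ taking the value $1$ on $\partial\delta_j$, and label the tail by the change of this class under monodromy. The result is a cycle with local coefficients.

Its Poincar\'e dual gives a bounded closed $2$-form $\sigma_j$ that vanishes on the fibres and near the nodal fibres. The integrals $\pm\int_\gamma\sigma_j$ are the coordinates of $\gamma$ in $\Gamma/\Z\delta$. Add to $\eta$ a small generic combination of these forms, for all $p$. This preserves the earlier properties and achieves (4).

\emph{Step 5: the almost complex structure.} By positivity, $s\omega+t\eta$ is nondegenerate for $(s,t)\ne0$. So $\omega$ and $\eta$ span a positive definite plane for the wedge pairing. At each point, the forms of positive square orthogonal to this plane make up two opposite convex cones. Choose a section $\eta'$ of one of them. Up to sign, take it to be the K\"ahler form of the elliptic fibration near the nodal fibres, and $d\theta_1\wedge d\theta_2-d\ell_1\wedge d\ell_2$ on the end.

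The span of $\eta$ and $\eta'$ is the space of anti-invariant $2$-forms of an almost complex structure $\pm J$. The projection of $\omega$ orthogonal to this span has positive square, so $\omega$ tames one of the two signs. This $J$ satisfies (1) and (2). It is bounded and uniformly tame on the end, so it is geometrically bounded. Finally, $|\int\sigma_j|\le C\int\omega$ on $J$-holomorphic curves, which gives (5).
\end{proof}

\section{Floer Theory and the Family Floer Mirror}\label{ff}

\subsection{Construction of the Mirror}\label{floer}
Let $\Lambda$ be the Novikov field with complex coefficients and real exponents. Analytic spaces are taken in the sense of Berkovich. The affine structure defines the semi-flat space $X^{sf}\to B_0$, which is locally the valuation map $(\Gm^{\an})^2\to\R^2$. Each integral affine function $\ell$ gives a monomial $z^\ell$, with $\val z^\ell=\ell$ and $z^{\ell+c}=T^cz^\ell$. We write $z^\gamma=z^{\ell_\gamma}$. The valuation of a function \emph{at} a point of the base means its minimum over the fibre.

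Let $\cG$ be the sheaf of automorphisms of $X^{sf}$ of the form $z^\ell\mapsto z^\ell(1+r_\ell)$ with $\val r_\ell>0$. The form $\Omega=d\log z_1\wedge d\log z_2$ defines a Poisson bracket with $\val\{f,g\}\ge\val f+\val g$ at each point of the base. Let $\fh$ be the sheaf of functions of positive valuation modulo constants, and let $\fh^E$ be the ideal of those of valuation at least $E$. Their flows form sheaves of groups
\[
\cH^E=\exp\fh^E\ \subset\ \cH=\exp\fh\ \subset\ \cG ,
\]
and $\cH^E$ is normal in $\cH$. We call the elements of $\cH$ \emph{Hamiltonian}.

The local model at a node \cite[Section 8]{KS1} is
\[
\cV=\{\xi_+\xi_-=1+x\}\subset(\Gm\times\mathbb A^2)^{\an}.
\]
It maps to the plane $\{(t,\alpha_+,\alpha_-):\alpha_++\alpha_-=\min(0,t)\}$ by $t=\val x$ and, for $t\ne0$, by $\alpha_\pm=\val\xi_\pm$. For $t=0$ we set
\[
\alpha_+=-\alpha_-=\min(0,\val\xi_+)-\min(0,\val\xi_-).
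\]
Thus $\val\xi_\pm\ge\alpha_\pm$ everywhere. The pair $(x,\xi_\pm)$ is a semi-flat chart away from the ray $\{t=0,\ \alpha_\mp\le0\}$. The two charts differ by the Hamiltonian wall-crossing with function $1+x$ where $t>0$, and $1+x^{-1}$ where $t<0$. Near a node $p$ we identify this plane with $B$, so that $x=z^\delta$.

Call a tame $J$ \emph{confining} if, for each $E$, every compact subset of $B$ is surrounded by an annulus whose preimage is crossed by no connected $J$-holomorphic curve of area at most $E$. By monotonicity, geometrically bounded structures are confining. For a confining $J$ the moduli spaces of discs are compact. Give the fibres their translation-invariant spin structures. The family Floer mirror $\check X\to B_0$ is then defined, and we use the following facts about it.

\begin{enumerate}
\item[(F1)] \emph{Charts} \cite{Fu,Tu,Yuan}. Each point of $B_0$ has a convex neighbourhood $V$ such that every point of $V$ determines a chart $\check X|_V\cong X^{sf}|_V$. The charts at the two ends of a path $c\subset V$ differ by an element $\Phi_c\in\cG(V)$. The monomials in $\log\Phi_c$ are of the form $z^\gamma$, where $\gamma$ is a sum of classes of stable holomorphic discs with boundary on fibres over $c$. If $\gamma$ is the class of a disc of area $a$ over a point of $V$, then $\ell_\gamma\geq a/2$ throughout $V$.

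\item[(F2)] \emph{Invariance} \cite{Fu,Tu,Yuan}. The part of $\check X$ over an open set depends on $\pi$ only through its restriction over that set. Suppose that along a path of tame structures, discs of bounded area with boundary in a compact set stay in a compact set. Then the mirrors at the two ends are isomorphic, by a map that lies in $\cG$ in the charts.

\item[(F3)] \emph{The nodal fibre} (\cite[Theorem 4.44]{Lin1} and \cite[Theorem 6.15]{Lin2}; see \cite[Section 2.4]{Lin3}). Let $J$ be the Ooguri--Vafa structure near a nodal fibre, and fix $d$. Close enough to the node, and modulo terms of valuation greater than $d|w|$, the transformation across the ray $\pm w>0$ is that of $\cV$, with wall function $1+z^{\pm\delta}$. This is a local statement, because discs of small area stay near the nodal fibre.
\end{enumerate}

The mirror does not depend on the confining structure. This follows by a device of Groman \cite{Gr1}. Given $J_0$ and $J_1$, choose disjoint annuli $A_k$ and $A_k'$ tending to infinity that confine area $k$ for $J_0$ and $J_1$ respectively. Choose $J_2$ equal to $J_0$ over the $A_k$ and to $J_1$ over the $A'_k$. Join $J_0$ to $J_2$ by a path constant over the $A_k$, and $J_2$ to $J_1$ by a path constant over the $A_k'$. Then (F2) applies to both paths.

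\subsection{Location of the Walls}
From here to the end of Section \ref{periods}, $\pi$ is nodal and $(\eta,J)$ is as in Proposition \ref{eta}.

A disc of class $\gamma$ over $u$ has $\ell_\gamma(u)>0$ and lies in the group
\[
\Gamma_u=\{\gamma\in\Gamma:y_\gamma(u)=0\}.
\]
If $\gamma\ne0$ and $\partial\gamma=0$, then $y_\gamma$ is a nonzero constant, by Proposition \ref{eta}(4). So $\partial$ is injective on $\Gamma_u$. The points with $\Gamma_u=0$ are dense, and we use only the charts attached to such points.

For $0\neq\gamma\in\Gamma_u$, the set $W_\gamma=\{y_\gamma=0\}$ is a smooth curve through $u$, and $\ell_\gamma$ is strictly monotone along it. We call the half on which $\ell_\gamma<\ell_\gamma(u)$ \emph{incoming} and the other half \emph{outgoing}. The outgoing direction is given by an injective linear function of $\gamma$.

Fix $u$ and $E$. By Gromov compactness we can shrink $V$ so that the discs over $V$ of area at most $2E$ have finitely many classes, all represented by discs over $u$. These classes span a strictly convex cone in $\Gamma_u\otimes\R$. We work modulo terms whose valuation at $u$ exceeds $E$.

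By (F1), $\Phi_c$ is trivial if $c$ misses the corresponding curves. Suppose $c$ crosses once the incoming ($-$) or outgoing ($+$) half of $W_\gamma$, with $\gamma$ primitive, in the direction of increasing $y_\gamma$. Then
\[
\Phi_c=\exp\Bigl(\sum_{k\geq1}z^{k\gamma}\,\partial_{n^\pm(k\gamma;u)}\Bigr),\qquad n^\pm(k\gamma;u)\in H^1(L_u;\C),
\]
where $\partial_n$ is the logarithmic vector field defined by $n$. These coefficients do not depend on $E$, and each is constant along its half-curve near $u$. The term $z^\gamma\partial_n$ is Hamiltonian exactly when $n(\partial\gamma)=0$.

We use two notions of a \emph{bad} coefficient: nonzero, or not Hamiltonian. For either notion put
\[
e(u)=\inf\{\ell_\gamma(u):n^-(\gamma;u)\text{ is bad}\}\in(0,\infty].
\]

\begin{lem}\label{flow}
If $n^+(\gamma;u)$ is bad, then $e(u)\le\ell_\gamma(u)$. The function $e$ is lower semicontinuous. If $e(u)$ is finite, then $e(u)=\ell_\gamma(u)$ for a class $\gamma$ represented by a union of discs over $u$, and $e\le\ell_\gamma$ on the incoming half of $W_\gamma$ near $u$.
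\end{lem}

\begin{proof}
A small loop around $u$ has trivial $\Phi$. So the product of the outgoing transformations, ordered by slope, equals the product of the incoming ones in the opposite order. In a nilpotent group graded by a strictly convex cone, the ordered factorization by slopes exists and is unique \cite[Section 10]{KS1}.

The terms that are not bad form a graded Lie subalgebra. Truncate at valuation $\ell_\gamma(u)$. If all the incoming factors lie in the corresponding subgroup, then by uniqueness so do all the outgoing factors. This proves the first claim. The other claims follow, since only finitely many classes of bounded area occur near $u$ and their coefficients are constant along the half-curves.
\end{proof}

In particular, suppose $e(u)$ is finite and $\psi$ is a Lipschitz function with $|d\psi|\le\frac12|d\ell_\gamma|$ along this incoming half-curve. Then $u$ is not a local minimum of $e+\psi$.

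\begin{prop}\label{nearnode}
Let $p$ be a node and $E>0$. On some punctured neighbourhood of $p$, all the coefficients $n^\pm(\gamma;u)$ with $\ell_\gamma(u)\le E$ agree with those of the model $\cV$.
\end{prop}

\begin{proof}
Near $p$ the function $Z_\gamma=\ell_\gamma+iy_\gamma$ is holomorphic, and $Z_\delta=w$. Discs with class in $\Z\delta$ occur only over the real axis.

By Proposition \ref{eta}(5), finitely many nonzero elements of $\Gamma/\Z\delta$ are represented by curves of area at most $E+1$. On each closed half-disc $\pm\im w\geq0$, choose a lift $\gamma_0$ of each of them. We have $dZ_{\gamma_0}/dw=O(\log|w|)$. Together with Proposition \ref{eta}(4), this gives $c,r>0$ such that
\[
|y_{\gamma_0}|\ge2c,\qquad|dZ_{\gamma_0}/dw|\le c/|w|\qquad\text{for }0<|w|\le r .
\]
If $\gamma=\gamma_0+k\delta$ lies in $\Gamma_u$, then $|k\im w|\geq2c$. Hence
\begin{equation}\label{steep}
\im w\ne0\qquad\text{and}\qquad|dZ_\gamma/dw|\ge c/|w| .
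\end{equation}

Let bad mean nonzero, and let $K$ be the set of non-real $w$ with $|w|\le r$ and $e(w)\le E$. By \eqref{steep} and Gromov compactness, $K$ does not accumulate at nonzero real points. So it is closed in the punctured disc.

Suppose that $w_0\in K$ and $|w_0|<r\exp(-2E/c)$. Put $\psi=\frac c2\bigl|\log|w/w_0|\bigr|$. The function $e+\psi$ attains a minimum on $K$, which is at most $E$. At the minimum point $\psi\le E$, so $|w|<r$ and the point is a local minimum. But along the curve $W_\gamma$ of Lemma \ref{flow} we have $|d\ell_\gamma|=|dZ_\gamma|\ge2|d\psi|$, by \eqref{steep}. This is a contradiction.

So for $|w|<r\exp(-2E/c)$, all the coefficients of area at most $E$ vanish off the real axis. On the real axis only multiples of $\pm\delta$ occur, by \eqref{steep}. Their coefficients are therefore constant along the two rays as we move towards $p$, and (F3) determines them.
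\end{proof}

\begin{prop}\label{ham}
The charts of $\check X$ differ by Hamiltonian automorphisms.
\end{prop}

\begin{proof}
Let bad mean not Hamiltonian, and suppose that $e(u_0)=E<\infty$. By Proposition \ref{nearnode}, $e>E$ near the nodes. Put $\psi=\epsilon\max(h-C,0)$, with $C$ so large that $\psi(u_0)=0$ and $\psi$ is supported in the end. For small $\epsilon$, Proposition \ref{eta}(3) gives $|d\psi|\le\frac12|d\ell_\gamma|$ along every $W_\gamma$.

The set $\{e+\psi\le E\}$ is a nonempty compact subset of $B_0$. So $e+\psi$ has a minimum, which contradicts Lemma \ref{flow}. Hence all the coefficients are Hamiltonian. By subdividing $c$, we see that $\Phi_c$ is a product of Hamiltonian transformations modulo terms of arbitrarily high valuation. Thus $\Phi_c\in\cH$.
\end{proof}

It follows that $\Omega$ and the sheaves $\fh$, $\cH$ are defined on $\check X$. The \emph{Hamiltonian charts}, that is, the charts differing from those of (F1) by elements of $\cH$, form an $\cH$-torsor on $B_0$.

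\section{Compactification of the Family Floer Mirror}\label{compact}

\subsection{A Vanishing Lemma}
A section of a sheaf over a compact set means a germ along that set. In the base of $\cV$, a \emph{box} is a set
\[
R_\epsilon=\{|t|\le\epsilon,\ \alpha_+\ge-\epsilon,\ \alpha_-\ge-\epsilon\}.
\]
The boxes form a neighbourhood basis of the node. We extend $\fh^E$ over the node using analytic functions on $\cV$.

\begin{lem}\label{vanish}
Let $K$ be a compact convex set in a semi-flat chart, or a box. For $0<E<E'$,
\[
H^1(K,\fh^E)=H^1(K,\fh^E/\fh^{E'})=0 .
\]
\end{lem}

\begin{proof}
Suppose $K$ is cut into $K_1$ and $K_2$ along a segment or point $I$. Say that the cut \emph{splits} for a sheaf if every section over $I$ is a sum of sections over $K_1$ and $K_2$. In that case, by Mayer--Vietoris, $H^1(K)$ injects into $H^1(K_1)\oplus H^1(K_2)$.

Let $K$ be convex and cut by a line. Thicken $K$ and $I$ slightly, and expand a function near $I$ in monomials. By convexity, the minimum of an affine function $\ell$ over at least one of the two halves is attained on the thickened $I$. Assign $z^\ell$ to that half. This preserves convergence and lower bounds for the valuation, so the cut splits for $\fh^E$.

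A nonzero class in $H^1(K,\fh^E)$ would therefore remain nonzero on a nested sequence of convex sets shrinking to a point, which is impossible. In particular $H^1(I,\fh^{E'})=0$. So sections of $\fh^E/\fh^{E'}$ over $I$ lift to $\fh^E$, cuts split for the quotient sheaf too, and the same argument applies to it.

Now let $K=R_\epsilon$. A given class vanishes on some smaller box $R_{\epsilon'}$. We reach that box by cutting successively along $t=\epsilon'$, $t=-\epsilon'$, $\alpha_+=-\epsilon'$ and $\alpha_-=-\epsilon'$. Each piece removed is convex in a semi-flat chart. So it suffices to show that these four cuts split for $\fh^E$. As before, we apply what follows to slightly thickened sets.

On a slice $t=\pm\epsilon'$, the functions $x^i\xi_+^j$ $(j\geq0)$ and $x^i\xi_-^j$ $(j>0)$ form an orthogonal basis, because their leading terms run through all the monomials exactly once. Over any slice $t=\text{const}$ of the box, their valuation is at least $it-j\epsilon$, with equality on the cut. We assign them to the two sides according to the sign of $i$.

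On the segment $\alpha_\pm=-\epsilon'$ we expand in the monomials $x^i\xi_\pm^j$, $j\in\Z$. Those with $j\ge0$ extend inwards, and those with $j<0$ extend outwards, without decrease of the minimal valuation.
\end{proof}

\begin{lem}\label{convex}
Let $\cT$ be an $\cH$-torsor.
\begin{enumerate}
\item Over an open subset of $B_0$, a compatible system of sections of $\cT/\cH^E$, with $E\to\infty$, comes from a unique section of $\cT$.
\item Over a compact convex set in an affine chart, $\cT$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The claim is local. On a small compact convex set where $\cT$ is trivial, the logarithm turns the system into compatible sections of $\fh/\fh^E$. By Lemma \ref{vanish} they lift to $\fh$. The lifts form a Cauchy sequence, which converges over the interior.

(2) Enlarge the set slightly. By compactness, $\cT$ has local sections that agree modulo $\cH^\epsilon$ for some $\epsilon>0$. The group $\cH^{k\epsilon}/\cH^{(k+1)\epsilon}$ is the abelian group $\fh^{k\epsilon}/\fh^{(k+1)\epsilon}$. So by Lemma \ref{vanish} the section of $\cT/\cH^\epsilon$ lifts to all orders. Now apply (1).
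\end{proof}

\subsection{Filling in the Nodes}
The neighbourhood in Proposition \ref{nearnode} shrinks as $E$ grows. The next result gives an exact statement on a fixed neighbourhood.

\begin{prop}\label{fill}
Over a punctured neighbourhood of each node $p$, there is a Hamiltonian isomorphism $\check X\cong\cV$.
\end{prop}

\begin{proof}
Let $\cT$ be the torsor of local Hamiltonian isomorphisms $\check X\to\cV$. A point $u$ with $\Gamma_u=0$ determines one of them: compose the chart of (F1) at $u$ with the chart of $\cV$ for the half-disc $\pm\im w>0$ containing $u$. By Proposition \ref{nearnode}, these agree modulo $\cH^E$ on a punctured neighbourhood of $p$ that depends on $E$. We obtain compatible germs $\sigma_E$ of sections of $\cT/\cH^E$, for $E=1,2,\dots$.

Fix a box $R$ such that $\sigma_1$ is defined on $R\setminus p$. We construct compatible sections $s_E$ of $\cT/\cH^E$ over $R\setminus p$, modifying the germs as we go so that $s_E=\sigma_E$ near $p$. Start with $s_1=\sigma_1$.

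The local lifts of $s_E$ to $\cT/\cH^{E+1}$ form a torsor under $\fh^E/\fh^{E+1}$ over $R\setminus p$. The germ $\sigma_{E+1}$ trivializes this torsor near $p$, and so extends it over $R$. By Lemma \ref{vanish} the extension has a section $s_{E+1}$. Near $p$ we have $s_{E+1}=\exp(g)\sigma_{E+1}$ for a germ $g$ of $\fh^E$ at $p$. Replace each $\sigma_{E'}$ by $\exp(g)\sigma_{E'}$. This leaves $\sigma_1,\dots,\sigma_E$ unchanged, keeps the germs compatible, and completes the induction.

Lemma \ref{convex}(1) now gives a section of $\cT$ over the punctured interior of $R$.
\end{proof}

\subsection{Adding the Boundary}
\begin{lem}\label{sector}
Let $C$ be a strictly convex rational cone and $S=q+C$ a sector contained in the end of $B$. Then $\check X$ has a Hamiltonian chart over the interior of $S$.
\end{lem}

\begin{proof}
Choose an affine function $\lambda$ with $\lambda(q)=0$ whose differential is positive on $C\setminus0$, and put $P_k=S\cap\{\lambda\le k\}$. By Lemma \ref{convex} there is a Hamiltonian chart $s_k$ over each $P_k$. On $P_k$ we have $s_{k+1}=\exp(g)s_k$.

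Write $g=g^++g^-$, where $g^+$ collects the monomials $z^\ell$ with $d\ell\ge0$ on $C$. Then $g^+$ converges and has positive valuation on all of $S$.

For a monomial of $g^-$, the integral form $d\ell$ is at most $-c$ on one of the two generators $v$ of $C$ with $d\lambda(v)=1$. Here $c>0$ depends only on $C$ and $\lambda$. Since $P_j+(k-j)v\subset P_k$, we get $\val g^-\geq c(k-j)$ on $P_j$ for all $j\le k$.

Replace $s_{k+1}$ by $\exp(-g^+)s_{k+1}$. By the Baker--Campbell--Hausdorff formula, it now agrees with $s_k$ modulo terms of valuation at least $c(k-j)$ on $P_j$. After doing this for each $k$ in turn, the $s_k$ converge.
\end{proof}

Let $\bar B$ be the closed disc obtained from $B$ by adding an edge at infinity for each ray $v_i$ and a corner for each cone $\sigma_{i,i+1}$, as in the tropicalization of a toric surface.

\begin{prop}\label{proper}
There are a smooth, proper, connected analytic surface $\check Y$ and a continuous map $\bar\rho:\check Y\to\bar B$ with $\bar\rho^{-1}(B_0)=\check X$. The preimage of $\partial\bar B$ is an anticanonical cycle $\check D=\sum\check D_i$ of rational curves with intersection matrix $A$.
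\end{prop}

\begin{proof}
Glue in a copy of $\cV$ near each node, using Proposition \ref{fill}. The form $\Omega$ extends over it without zeros.

Subdivide the fan until each $\sigma_{i-1,i}\cup\sigma_{i,i+1}$, with the origin removed, lies in the interior of a narrow rational cone $C_i$. Lemma \ref{sector} gives a chart over a translate of $C_i$. In this chart, add the toric strata given by $v_i$ and its two adjacent cones. A neighbourhood of a point of $\partial\bar B$ meets $B$ in a half-strip or a translated cone. There a change of charts has the form $z^\ell\mapsto z^\ell(1+r_\ell)$ with $\val r_\ell>0$. Every monomial of $r_\ell$ has valuation bounded below on this set, and so is regular along the toric boundary. Hence the changes of charts extend and preserve the boundary.

Each $\check D_i$ has a toric neighbourhood, so it is a projective line of self-intersection $D_i^2$. The form $\Omega$ has simple poles along $\check D$. Locally on $\bar B$, the space $\check Y$ is an open subset of an analytified variety, and $\bar\rho$ is proper. So $\check Y$ is compact, Hausdorff and without boundary, which means that it is proper. It is connected because the fibres of $\bar\rho$ are.
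\end{proof}

\section{Comparison with the GHK Mirror}\label{comparison}

\subsection{Algebraicity}
\begin{prop}\label{alg}
The pair $(\check Y,\check D)$ is the analytification of a positive Looijenga pair. An isomorphism between neighbourhoods of the boundary in two such pairs agrees near the boundary with an isomorphism of the pairs.
\end{prop}

\begin{proof}
Let $H$ be the divisor \eqref{H} on $\check Y$. The bundle $\cO(H)$ is ample on the curve $H$. So for large $k$ the maps
\[
H^1(\check Y,\cO((k-1)H))\longrightarrow H^1(\check Y,\cO(kH))
\]
are surjective. These spaces are finite-dimensional by Kiehl's theorem, so the maps are eventually bijective. Then the sections of $\cO(kH)|_H$ lift to $\check Y$, and $\cO(kH)$ is globally generated.

Let $\check Y\to Y_0$ be the Stein factorization of the resulting map. The normal surface $Y_0$ is finite over a projective space, so it is projective by GAGA. The map is an isomorphism near $\check D$ and contracts finitely many curves. Their intersection matrix is negative definite, so some combination of them is relatively ample \cite{Co}. Hence $\check Y$ is projective. It has an anticanonical cycle of rational curves, so it is rational.

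The contracted curves have degree zero against $K_{\check Y}=-\check D$. So $\check Y$ is the minimal resolution of $Y_0$. Since $Y_0$ is normal and $H$ is ample on it, $H^0$ and $H^1$ of $\cO_{Y_0}(-jH)$ vanish for large $j$. Therefore the ring $\bigoplus_k H^0(Y_0,\cO(kH))$ can be computed on the formal neighbourhood of $\check D$. This neighbourhood thus determines $Y_0$ and $\check Y$.
\end{proof}

\subsection{The Lattice and the Periods}\label{periods}
We compactify $X$ topologically to $\bar\pi:\bar X\to\bar B$. Over the $i$th edge we collapse the circles of class $m$ with $d\ell_m(v_i)=0$, and over the corners we collapse the whole torus. Identify $H_1(L_u)$ with $H^1(L_u)$ by the intersection form. Then this amounts to adding the complex toric boundary in the charts of Proposition \ref{proper}, compatibly with the symplectic orientation. So $\bar X$ is a closed oriented manifold with $H_1(\bar X)=0$, and $\bar X\setminus X$ is a cycle of spheres $\bar D_i$ with intersection matrix $A$. The exact sequence of the pair $(\bar X,X)$ gives
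\begin{equation}\label{perp}
\bar D^\perp\cong H_2(X,\Z)/\Z F .
\end{equation}

\begin{prop}\label{per}
There is an isometry $\mathsf c:\Pic\check Y\to H^2(\bar X,\Z)$ with $\mathsf c(\check D_i)=\bar D_i$. The period point of $(\check Y,\check D)$ is $L\mapsto T^{\pm\omega(\mathsf c(L))}$, with a sign independent of $L$.
\end{prop}

\begin{proof}
\emph{The map.} Each fibre of $\bar\rho$ is an affinoid with smooth reduction. The reduction is $\Gm^2$, $\Gm$, a point, or $\mathbb A^2\setminus\{\xi_+\xi_-=1\}$. These have trivial Picard groups, and hence so do the fibres \cite{HP}. By approximation, a line bundle that is trivial on a fibre is trivial near it. Therefore
\[
\Pic\check Y=H^1(\bar B,\bar\rho_*\cO^\times).
\]

The units of the four reductions are monomials. So a unit near a fibre can be written uniquely as $az^\ell\exp(g)$, where $\val g>0$ and $g$ has no constant term. The constant term is the residue of $g\Omega$ along a torus fibre, so it is invariant under $\cH$. An element of $\cH$ multiplies $z^\ell$ by the exponential of a function with no constant term. Thus the monomial $az^\ell$ does not depend on the Hamiltonian chart. We obtain a map from $\bar\rho_*\cO^\times$ to the sheaf $\cA$ of monomials, which fits into an exact sequence
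\begin{equation}\label{mono}
1\longrightarrow\Lambda^\times\longrightarrow\cA\longrightarrow\cL\longrightarrow0 .
\end{equation}

The sheaf of slopes $\cL$ has stalk $H_1(L_u)$ on $B_0$ and $\Z\,\partial\delta$ at a node. On the $i$th edge its stalk consists of the slopes vanishing on $v_i$, and at a corner it is $0$. The intersection form on the fibres therefore identifies $\cL$ with $R^1\bar\pi_*\Z$. The base $\bar B$ is a disc, and $R^2\bar\pi_*\Z$ is the extension by zero of the constant sheaf on $B$. So the Leray spectral sequence gives $H^1(\bar B,\cL)=H^2(\bar X,\Z)$.

Let $\mathsf c(L)$ be the class of the slopes of the transition functions of $L$. The divisors $\check D_i$ and $\bar D_i$ have the same monomial local equations, so $\mathsf c(\check D_i)=\bar D_i$.

\emph{Isometry.} For a local regular $2$-form $f\Omega$ on $\check Y$, let $\Res(f\Omega)$ be the constant term of $f$. It is locally constant on $\bar B$. It vanishes near $\partial\bar B$, because $f$ vanishes on $\check D$. Coherent sheaves have no higher direct images under $\bar\rho$, so we get a linear map
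\[
\Res:H^2(\check Y,K_{\check Y})\longrightarrow H^2_c(B,\Lambda)=\Lambda .
\]
For units $f$ and $f'$, the residue of $d\log f\wedge d\log f'$ is the intersection number of their slopes. Hence, up to a universal sign, $\Res$ sends the cup product of the Hodge classes of $L$ and $L'$ to $\mathsf c(L)\cdot\mathsf c(L')$.

That cup product is $L\cdot L'$ times a fixed generator of $H^2(\check Y,K_{\check Y})$. So $\mathsf c(L)\cdot\mathsf c(L')$ is a fixed multiple of $L\cdot L'$. Taking $L=\check D_i$ and $L'=\check D_{i+1}$ shows that the multiple is $1$.

\emph{Bijectivity.} By the affine Gauss--Bonnet theorem \cite[Section 6.5]{KS1}, the number of nodes of an affine plane is determined by its end. The base of the standard fibration of $(\check Y,\check D)$ has the same end as $B$. So $\pi$ has $e(\check Y\setminus\check D)$ nodes, and $\bar X$ has the same Euler number as $\check Y$. Thus $\mathsf c$ is an isometric embedding of a unimodular lattice into a lattice of the same rank. It is therefore bijective.

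\emph{Periods.} Let $L\in\check D^\perp$ have period $\varphi$. Then $L|_{\check D}$ is given by locally constant transition functions with holonomy $\varphi$. So the class of $L$ in $H^1(\bar B,\cA)$ restricts on $\partial\bar B$ to the image of $\varphi\in H^1(\partial\bar B,\Lambda^\times)$.

Since $H^0(\partial\bar B,\cL)=0$, the class $\mathsf c(L)$ lifts uniquely to $H^1(\bar B,\partial\bar B;\cL)$. It follows that $\varphi^{\pm1}$ is the image of this lift under the connecting map of \eqref{mono},
\[
H^1(\bar B,\partial\bar B;\cL)\longrightarrow H^2(\bar B,\partial\bar B;\Lambda^\times)=\Lambda^\times .
\]

The sequence \eqref{mono} is the push-out, along $c\mapsto T^c$, of the sequence $0\to\R\to\mathrm{Aff}\to\cL\to0$ of integral affine functions. Represent the lift by a balanced graph in $B$ whose edges $s$ carry slopes $m_s$. The connecting map of the affine sequence sends it to $\pm\sum_s\int_sd\ell_{m_s}$. Up to sign, this is the symplectic area of the cycle swept out by circles of class $m_s$ over the edges. That cycle corresponds to $\mathsf c(L)$ under \eqref{perp}.
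\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\pi$ now be as in Definition \ref{setting}, and let $N$ be a union of small disjoint closed discs around its singular values. Lemma \ref{nodal} gives a nodal fibration that agrees with $\pi$ outside $N$. Propositions \ref{eta}, \ref{proper} and \ref{alg} give a Looijenga pair $(\check Y_N,\check D)$ with a map $\bar\rho_N$. By (F2) and the independence of $J$,
\begin{equation}\label{emb}
\check X|_{B\setminus N}\cong\bar\rho_N^{-1}(B\setminus N)\subset\check Y_N .
\end{equation}

Let $N'\subset N$. The charts of $\check Y_N$ and $\check Y_{N'}$ over a sector differ by an element of $\cG$. As in Proposition \ref{proper}, this element extends over $\check D$. By Proposition \ref{alg} it is induced by an isomorphism $\check Y_N\cong\check Y_{N'}$. The two embeddings \eqref{emb} then agree near $\check D$, and hence on the connected space $\check X|_{B\setminus N}$. Letting $N$ shrink, we obtain an open embedding of $\check X$ into a single surface $\check Y\setminus\check D$.

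The complement of \eqref{emb} in $\check Y\setminus\check D$ has one compact connected component over each disc of $N$. These components are nested as $N$ shrinks. Send the intersection of each nested family to the corresponding singular value. This extends $\check X\to B_0$ to a map $\rho$ that agrees with $\bar\rho_N$ outside $N$ and has the same preimage of each disc of $N$. So $\rho$ is continuous, proper and surjective.

Let $(Y,D)$ be any generic complex pair whose Picard lattice, with its boundary classes, is isometric to $H^2(\bar X,\Z)$. Such a pair exists by Proposition \ref{per}: take a generic pair with the same toric model as $\check Y$. Let $\iota$ be the isometry \eqref{perp}, multiplied by the sign in Proposition \ref{per}. That proposition and Theorem \ref{LZ} give $\check Y\setminus\check D\cong\widetilde U_\omega$.

Finally, an exceptional curve of $\widetilde U_\omega\to U_\omega$ has square $-2$ and period $1$, so $\omega$ vanishes on its class. This proves the last assertion. \qed

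\section{Family Floer Mirrors of Rational Elliptic Surfaces}\label{examples}

\subsection{Proof of Corollary \ref{cor}}
(1) Place $D'$ over $u=\infty$, and let $\Omega'$ be any holomorphic $2$-form on $Y'\setminus D'$ with a simple pole along $D'$. The rotation has $\omega=\re\Omega'$, and its singular fibres are elliptic. Hein's metrics \cite{He} have bounded curvature and injectivity radius at least $c(\log r)^{-1/2}$ at large distance $r$. So the rotated complex structure is confining, by monotonicity. It remains to show that the end is positive.

Put $\beta=\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56$ for $D'$ of type $II$, $III$, $IV$, $I_n^*$, $IV^*$, $III^*$, $II^*$ respectively. The monodromy at infinity has trace $2\cos2\pi\beta<2$. Hence the periods of $\Omega'$ have unique primitives $Z_m$ near infinity that are linear in $m$ and compatible with the monodromy. The functions $\re Z_m$ are linear coordinates, and they define an Euler vector field.

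By Kodaira's description of the periods, there is a basis in which the functions $P_i=u\,dZ_i/du$ satisfy
\[
P_1=cu^\beta(1+o(1)),\qquad P_2=\tau P_1 .
\]
Here $\tau$ either converges in the upper half-plane or equals $\frac{in}{2\pi}\log u+O(1)$. Integration gives
\[
Z_1=P_1/\beta+o(|P_1|),\qquad Z_2=P_2/\beta+o(|P_1|\im\tau).
\]
Write the Euler field as $\dot u=(1/\beta+g)u$. Its defining equations are $\re(gP_i)=\re(Z_i-P_i/\beta)$. Since $\re\tau$ is bounded on a fundamental domain, they force $g\to0$.

So the Euler field is transverse to large circles and forward complete, and its flow identifies the end of $B$ with the end of an integral linear cone. This cone is positive by the trace criterion of Section \ref{cones}.

(2) Start with the standard fibration of a generic positive pair $(Y,D)$. It has $\bar X\cong Y$ and $[\omega]=0$. Modulo $F$, every class in $H_2(X,\R)$ is represented by a compact labelled graph in $B_0$: write it as a sum of thimbles, and replace the end of each thimble by a loop around its node.

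As in Step 4 of Proposition \ref{eta}, the Poincar\'e dual of the graph is a closed $2$-form that vanishes on the fibres and is supported over a compact subset of $B_0$. Adding a small form of this kind to $\omega$ preserves the fibration and its end. The lattice $D^\perp$ is definite by the Hodge index theorem, so these forms realize a neighbourhood of $0$ in $\Hom(D^\perp,\R)$. Rescaling $\omega$ gives every class. \qed

\subsection{Proof of Theorem \ref{seven}}
The group $H_2(X_*)$ is generated by the components of the singular fibre, on which $\Omega'$ vanishes. So $(\check Y,\check D)$ has trivial period point. By the Torelli theorem \cite[Theorem 1.8]{GHK2}, it is the base change of the complex pair with trivial periods. The functions $Z_m$ are constant multiples of $u^\beta$. Hence $B$ itself is the cone $B_\infty$, which is a flat Euclidean cone of angle $2\pi\beta$.

\emph{Comparison near infinity.} Let $X^\circ$ be the right-hand side in the theorem. It is the set of points of $(\check Y\setminus\check D)^{\an}$ that specialize into the boundary of the complex pair. Subdivide so that all $D_i^2<0$. Then the formal neighbourhood of each $D_i$ is toric over $\C$, and the toric coordinates make $X^\circ$ an affinoid torus fibration $\rho^\circ$ over $B_\infty\setminus0$ \cite[Proposition 3.6]{Yu}; see also \cite{NXY}.

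Near $\check D_i$, the monomials of a given slope for $\rho^\circ$ and for $\rho$ have the same divisor. Their ratio is a unit near a projective line, so its valuation is constant near that line. Thus $\rho^\circ$ and $\rho$ differ by a translation near $\check D_i$. The translations agree at the nodes of $\check D$, so they define a vector fixed by the monodromy, which must be zero. Therefore $\check X_*$ and $X^\circ$ are isomorphic over the complement of a large disc in $B$.

\emph{Extension inwards.} Suppose the isomorphism is defined outside the closed Euclidean disc of radius $r>0$. Near a point $b$ of its boundary, write it in charts as $z^\ell\mapsto a_\ell z^\ell(1+r_\ell)$, where $\val r_\ell>0$ on the outer side. The Laurent series $r_\ell$ converge, with positive valuation, on the convex hull of that outer region. The disc is strictly convex, so this hull is a neighbourhood of $b$.

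The local extensions are unique, so they glue, and the isomorphism extends to a smaller radius. The infimum of the possible radii is therefore $0$, and $\check X_*\cong X^\circ$.

\emph{The equations.} For $I_0^*$ the cone has angle $\pi$ and monodromy $-1$. The rays $(1,0)$, $(1,1)$, $(0,1)$ give a triangle of $(-1)$-curves. So, up to toric blow-ups, $\check Y$ is a weak cubic surface and $\check D^\perp=D_4$.

For $IV^*$, $III^*$, $II^*$ the cone has angle $2\pi/3$, $\pi/2$, $\pi/3$, and a single ray gives a unimodular fan. The boundary is then an irreducible nodal curve of square $3$, $2$, $1$. So $\check Y$ is a weak del Pezzo surface of that degree, and $\check D^\perp=E_6$, $E_7$, $E_8$. In each of the four cases, the Picard lattice with its boundary classes is unique up to isometry.

Close up the four surfaces of the theorem in $\mathbb P^3$, $\mathbb P^3$, $\mathbb P(1,1,1,2)$ and $\mathbb P(1,1,2,3)$. Here $(x_1,x_2,x_3)$ has weights $(1,1,1)$, $(1,1,1)$, $(1,1,2)$ and $(1,2,3)$ respectively. The curves at infinity are
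\[
x_1x_2x_3=0,\quad x_1x_2x_3=x_2^3+x_1^2x_3,\quad x_3^2+x_1x_2x_3=x_1^3x_2,\quad x_3^2+x_1x_2x_3=x_2^3 .
\]
They are anticanonical cycles of the required types, and the closures are smooth along them. The weighted Euler relation shows that the origin is the only singular point. Its type is $D_4$, $E_6$, $E_7$, $E_8$ respectively.

So on the minimal resolution, the $(-2)$-curves generate $D^\perp$, and the period point is trivial. By the Torelli theorem these surfaces are the $U_*$. Since $x_1,x_2,x_3$ generate $\C[U_*]$, the set $X^\circ$ is the locus $\max_i|x_i|>1$. \qed

\section{Further Remarks}
When $D'$ has type $II^*$, the lattice $D^\perp$ is zero, and the cone does not depend on $Y'$. So the deformations of $X_{II}$ with two nodal fibres have family Floer mirrors that compactify to the same del Pezzo surface of degree five, as expected in \cite{CL}.

We have not treated a fibre $D'$ of type $I_n$, $n\geq 0$. There the end is not a positive cone, so Theorem \ref{main} does not apply. Also, the sets $\rho^{-1}(p)$ over the singular values are obtained here by analytic geometry. We do not describe their points as Lagrangian branes supported on the singular fibres.

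\appendix
\section{Proof of Lemma \ref{nodal}}\label{app}
We may assume that $N$ is a small disc around one singular value.

Suppose first that the fibre is elliptic. Choose the coordinate $u$ so that the Weierstrass model is $y^2=x^3+g_2(u)x+g_3(u)$ and $\omega=\re\Omega_0$, where $\Omega_0=du\wedge dx/y$. Let $R$ be the root lattice spanned by the components that miss the section, so that $H_2(\pi^{-1}N)=\Z F\oplus R$.

Adding polynomials of large degree to $g_2$ and $g_3$ gives a versal deformation of the du Val point. After a finite base change it has a simultaneous resolution $(X_s,\Omega_s)$ over a smooth base \cite{Br}. The period map $s\mapsto[\Omega_s]\in\Hom(R,\C)$ is a submersion at $0$ \cite{Lo}.

The locus where $\re\Omega_s$ vanishes on $R$ is therefore a real submanifold whose tangent space spans the whole tangent space over $\C$. It is not contained in the proper analytic subset where the discriminant has a multiple root. So it contains arbitrarily small $s$ for which $X_s$ has only $I_1$ fibres.

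Identify $X_s$ smoothly with $\pi^{-1}N$, preserving the fibres over an annulus $A_0$ near $\partial N$. The image of $H_2(\pi^{-1}A_0)$ in $H_2(\pi^{-1}N)$ lies in the radical $\Z F$ of the intersection form. Hence $\re(\Omega_s-\Omega_0)=d\mu_s$ over $A_0$, with $\mu_s\to0$ as $s\to0$.

Let $\chi$ be a cut-off function on the base, with $d\chi$ supported in $A_0$. The form $\omega+d(\chi\mu_s)$ vanishes on the fibres, and it interpolates between $\re\Omega_s$ inside and $\omega$ outside. Call the resulting symplectic form $\tilde\omega$.

The difference $\tilde\omega-\omega$ has compact support in $\pi^{-1}N$ and has no periods there. So its class in $H^2_c(\pi^{-1}N)$ is a multiple of the Poincar\'e dual of $F$. We remove this class by adding to $\tilde\omega$ a small $2$-form pulled back from $A_0$. Moser's argument now gives a diffeomorphism supported in $\pi^{-1}N$ that pulls $\tilde\omega$ back to $\omega$. It pulls the deformed fibration back to a Lagrangian fibration of $(X,\omega)$ with only focus-focus fibres over $N$.

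If a focus-focus fibre has several singular points, small nodal slides separate them \cite{Sy}. Finally, gluing Ooguri--Vafa models into the regular part gives a nodal fibration with the same affine base. By Symington's uniqueness theorem (\cite{Sy}; see \cite[Theorem 8.5]{Ev}), its total space is symplectomorphic to $X$, by a map that preserves the fibres outside any prescribed neighbourhood of the nodes. Pulling this fibration back proves the lemma. \qed

\end{document}
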